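\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}

\DeclareMathOperator{\D}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}

\title{\textsc{\textbf{Mean-Field Derivation and Well-Posedness of the non-Newtonian Stokes-Transport System}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the non-Newtonian Stokes-Transport system, on arbitrary time intervals, from the motion of $N$ well-separated rigid particles of general shape sedimenting in a nonlinear Stokes fluid. The result covers Carreau and Bingham fluids in every dimension, all power-law fluids in the plane, and power-law fluids with exponent $p$ close to $2$ in higher dimensions. For these fluids, when $p\le 2$, we prove that the limit system is globally well-posed in $L^q$ for $q>d$, and we obtain a rate of convergence. This threshold is sharp: for every power law with $p>2$, in every dimension, uniqueness fails for smooth initial data. The main tool is a large-scale bound on the strain rate of the suspension, which replaces the method of reflections of the Newtonian theory.
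\end{abstract}

\section{Introduction}

We are concerned with the non-Newtonian Stokes-Transport system
\begin{equation}\label{ST}
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=0\\
-\D\mathbb S(Du)+\nabla\pi=\big(\rho-\int\rho\big)g\\
\D u=0,\qquad \int u=0,
\end{cases}
\end{equation}
on the torus $\T^d=\R^d/\mathbb Z^d$, $d\ge2$. Here $\rho$ is a density of suspended particles, $u$ and $\pi$ are the velocity and the pressure, $Du$ is the symmetric part of $\nabla u$, and $g=-e_d$. The model case is the power law $\mathbb S(A)=|A|^{p-2}A$ with $p>1$.

The power-law system was introduced by Cobb and Lacour \cite{CL}, who also allow a factor $\nu(\rho)$ in the viscosity, and who construct global weak solutions. Their work leaves two basic questions open. Is \eqref{ST} the limit of a system of particles? Does the initial density determine the solution? We address both questions for viscosities that do not depend on $\rho$, which is the case produced by the dilute limit.

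\subsection{Physics of the Problem}

Let $\M$ be the space of trace-free symmetric $d\times d$ matrices. The fluid is described by a dissipation potential $F:\M\to\R_+$, and $\mathbb S=\nabla F$. We assume that, for some \emph{growth exponent} $p\in\,]1,\infty[$:
\begin{enumerate}
\item[(F1)] $F(0)=0$, and $F(A)-c|A|^p$ is convex and nonnegative for some $c>0$;
\item[(F2)] for some $\nu>0$, the function $G(A)=F(A)-\frac\nu p|A|^p$ is $C^2$ outside a bounded set, and $|\nabla^2G(A)|=o(|A|^{p-2})$ as $|A|\to\infty$.
\end{enumerate}
All Stokes problems will be treated as minimization problems, so $F$ need not be differentiable. The power law $F=\frac1p|A|^p$ and the Herschel-Bulkley law $F=\frac1p|A|^p+k|A|$ have growth exponent $p$. Fluids whose viscosity tends to a positive limit at high shear, such as the following, have growth exponent $2$ however strong their nonlinearity is. With $\nu,k>0$ and $1<m<2$, these are the Carreau law $\mathbb S=\big(\nu+k(1+|A|^2)^{\frac{m-2}2}\big)A$, the Sisko law $\mathbb S=(\nu+k|A|^{m-2})A$, and the Bingham law $F=\frac\nu2|A|^2+k|A|$.

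\medskip

We immerse in this fluid $N$ rigid particles $P_i=X_i+O_iP_i^0$. Here $X_i\in\T^d$, $O_i\in SO(d)$, and $P_i^0$ is a connected open set with barycenter $0$. Each particle has buoyant weight $g/N$, and inertia is neglected. The velocity $u_N$ of the suspension is then the mean-free minimizer of
\begin{equation}\label{micro}
\int F(Dv)-f_N(v),\qquad f_N(v)=g\cdot\Big(\frac1N\sum_{i=1}^N\fint_{P_i}v-\int v\Big),
\end{equation}
among the divergence-free fields $v\in W^{1,p}(\T^d)$ such that $Dv=0$ in every $P_i$. This is the variational form of the Stokes equations with no-slip conditions and balance of force and torque on each particle. The last term in $f_N$ is the uniform pressure gradient which carries the total weight on the torus. In $P_i$ we have $u_N(x)=U_i+A_i(x-X_i)$ with $A_i$ skew-symmetric, and the particles move according to
\begin{equation}\label{ODE}
\dot X_i=U_i=\fint_{P_i}u_N,\qquad \dot O_i=A_iO_i .
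\end{equation}
We wish to find the limit of the empirical measure $\mu_N(t)=\frac1N\sum_i\delta_{X_i(t)}$.

\subsection{Overview of Previous Results}

\subsubsection{Sedimentation of Many Particles}

For a Newtonian fluid in $\R^3$, Jabin and Otto \cite{JO} identified the regime in which the particles do not interact. The Stokes-Transport system was derived by H\"ofer \cite{Hofer}, for spheres at mutual distances $\gtrsim N^{-1/3}$ whose volume fraction $\phi$ satisfies $\phi\log N\to0$, and by Mecherbet \cite{Mech} for less separated configurations. H\"ofer and Schubert included Einstein's correction to the viscosity \cite{HS1} and a small inertia \cite{HS2}. Duerinckx \cite{Due} studied non-spherical particles in a perturbative regime. All these works use the linearity of the Stokes equations.

For non-Newtonian fluids, Feireisl, Hillairet and Ne\v casov\'a \cite{FHN} constructed solutions with finitely many bodies. Feireisl, Roy and Zarnescu \cite{FRZ} showed that $N$ bodies whose total volume is exponentially small in $N$ have no effect on the limit flow. We know of no earlier mean-field limit for rigid particles driving a nonlinear fluid.

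\subsubsection{Stokes-Transport Equations}

The Newtonian system is globally well-posed for bounded densities \cite{HS1,Leblond}, and down to the critical space $L^d$ \cite{MS,Cobb}. For the nonlinear system \eqref{ST}, the only result we are aware of is the existence theorem of \cite{CL}.

\subsubsection{Regularity for Non-Newtonian Fluids}

Diening, Kaplick\'y and Schwarzacher \cite{DKS} proved Campanato estimates for the planar power-law Stokes system. As they explain, the decay estimate on which their proof rests is an open problem in dimension three. Lipschitz bounds for integrands that are quadratic at infinity go back to Chipot and Evans \cite{CE}, and Fuchs and Seregin \cite{FS} obtained local bounds on the strain rate for Bingham-type fluids. Estimates valid only above a microscopic scale come from homogenization theory: see Avellaneda and Lin \cite{AL}, Armstrong and Smart \cite{AS} for convex functionals, and Duerinckx and Gloria \cite{DG} for random Newtonian suspensions.

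\subsection{Main Results}

\subsubsection{Principal Difficulties in the Problem}

To keep the particles apart, one needs a bound $|(U_i-U_j)\cdot(X_i-X_j)|\le L|X_i-X_j|^2$ for \emph{every} pair. In a Newtonian fluid this follows from the method of reflections, which writes $u_N$ as a sum of explicit one-particle flows. A nonlinear fluid has no superposition principle, and the energy estimate only controls averages over many particles. Moreover, to reach large times, $L$ must not deteriorate when the minimal distance decreases.

For the limit system, the difficulty is that the map $\rho\mapsto u$ is homogeneous of degree $1/(p-1)$ for the power law. It is therefore not Lipschitz at rest states when $p>2$.

\subsubsection{Statement of the Main Results}

We first isolate the one property of the particle-free fluid that we need. Set
\[
V(A)=|A|^{\frac{p-2}2}A,\qquad E(h,B)=\Big(\fint_B\Big|V(Dh)-\fint_BV(Dh)\Big|^2\Big)^{1/2}.
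\]
A \emph{$p$-Stokes field} in a ball $B$ is a divergence-free $h\in W^{1,p}(B)$ such that $\int_B|Dh|^{p-2}Dh:D\varphi=0$ for all divergence-free $\varphi\in W^{1,p}_0(B)$.

\begin{defi}\label{d:reg}
The exponent $p$ is \emph{regular} in dimension $d$ if there are $C,\alpha>0$ such that every $p$-Stokes field $h$ in a ball $B(x,s)$ satisfies
\[
E\big(h,B(x,\tau s)\big)\le C\tau^\alpha E\big(h,B(x,s)\big)\qquad\text{for all }0<\tau\le1 .
\]
\end{defi}

\begin{prop}\label{p:reg}
If $d=2$, every $p>1$ is regular. For every $d\ge3$ there is $\eps_d>0$ such that every $p$ with $|p-2|<\eps_d$ is regular.
\end{prop}

In particular, the growth exponent of the Carreau, Sisko and Bingham laws is regular in every dimension.

Let $r=r_N$ be the size of the particles, and set $\ell=N^{-1/d}$ and $\phi=Nr^d$. We make the following assumptions, with $c_0>0$ independent of $N$.
\begin{enumerate}
\item[(A1)] $P_i^0\subset B(0,r)$ and $|P_i^0|\ge c_0r^d$. The shapes may depend on $i$ and $N$.
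\item[(A2)] $|X_i(0)-X_j(0)|\ge2c_0\ell$ for $i\ne j$, and $\mu_N(0)$ converges weakly to some $\rho_0$.
\item[(A3)] $\phi\log^2N\to0$, and $N\phi^b\to\infty$ for some $b>0$ with $b\ge d-p$.
\end{enumerate}
For $p<d$ and $b=d-p$, the last condition says that the settling speed $(Nr^{d-p})^{-1/(p-1)}$ of an isolated particle is small compared with $\ell$. For $d=3$ and $p=2$, (A3) reads $N^{-1}\ll\phi\ll(\log N)^{-2}$.

Let $\rho_N^0$ be the density obtained by spreading each atom of $\mu_N(0)$ uniformly on $B(X_i(0),c_0\ell)$. By (A2), the $\rho^0_N$ are uniformly bounded. Hence $\rho_0\in L^\infty$ and $\|\rho_N^0-\rho_0\|_{\dot H^{-1}}\to0$.

\begin{thm}[Mean-field limit]\label{t:MF}
Assume {\rm(F1)--(F2)} with a regular exponent $p$, and {\rm(A1)--(A3)}. There is $L>0$ such that, for every $T>0$ and all $N$ large enough, every maximal solution of \eqref{ODE} exists on $[0,T]$ and satisfies
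\begin{equation}\label{dmin}
\min_{i\ne j}|X_i(t)-X_j(t)|\ge c_0e^{-Lt}N^{-1/d}.
\end{equation}
Moreover:
\begin{enumerate}[(i)]
\item The sequence $(\mu_N,u_N)$ is relatively compact in $C\big([0,T];\mathcal P(\T^d)\times W^{1,p}\big)$. Each limit point consists of a bounded weak solution $\rho$ of \eqref{ST} with initial datum $\rho_0$, and of its velocity field.
\item If $p\le2$, the whole sequence converges, and
\[
\sup_{t\le T}W_1\big(\mu_N(t),\rho(t)\big)\le C_T\Big(\|\rho_N^0-\rho_0\|_{\dot H^{-1}}+\phi^{1/2}+N^{-\frac{p-1}{dp}}\Big).
\]
\end{enumerate}
\end{thm}

\begin{thm}[Well-posedness]\label{t:WP}
Assume {\rm(F1)--(F2)}, and let $\rho_0\in L^q$ with $d<q<\infty$.
\begin{enumerate}[(i)]
\item There is a global weak solution with $\|\rho(t)\|_{L^k}\le\|\rho_0\|_{L^k}$ for all $k\in[1,\infty]$.
\item If $p$ is regular, every weak solution satisfies $|Du|\le L$, with $L=L(d,F,q,\|\rho_0\|_{L^q})$. Moreover $\rho(t)=\rho_0\circ\Phi_t^{-1}$, where the flow $\Phi_t$ of $u$ is volume preserving and $e^{Lt}$-bi-Lipschitz.
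\item If $p$ is regular and $p\le2$, the weak solution is unique. Two solutions with the same mean satisfy
\[
\|\rho_1(t)-\rho_2(t)\|_{\dot H^{-1}}\le e^{Ct}\|\rho_1(0)-\rho_2(0)\|_{\dot H^{-1}},
\]
where $C$ depends only on $d$, $F$, $q$ and the $L^q$ norms of the data.
\end{enumerate}
\end{thm}

\begin{thm}[Non-uniqueness]\label{t:NU}
Let $d\ge2$, $p>2$ and $F(A)=\frac1p|A|^p$. Let $\rho_0(x)=\varrho(x_d)$, where $\varrho\in BV(\T)$ is not constant. Then $\rho_0$ is a stationary solution of \eqref{ST}, with $u=0$. There is also a bounded global weak solution with initial datum $\rho_0$ such that, for small $t$,
\[
C^{-1}t^{\frac1{p-2}}\le\|Du(t)\|_{L^p}\le Ct^{\frac1{p-2}} .
\]
Delaying this solution gives a continuum of solutions with the same datum.
\end{thm}

Thus the planar power-law system is globally well-posed if and only if $p\le2$. For $p>2$, the extraction in Theorem \ref{t:MF} cannot be avoided (Remark \ref{r:extraction}).

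An arbitrary power law, in any dimension, can be reached by cutting off the viscosity at extreme shear rates. For $m>1$ and $0<\lambda\le1$, let $F_\lambda$ be the potential of
\[
\mathbb S_\lambda(A)=\min\big\{\max\{|A|,\lambda\},1/\lambda\big\}^{m-2}A .
\]
It satisfies (F1)--(F2) with growth exponent $2$.

\begin{cor}\label{c:all}
Let $d\ge2$ and $m>1$ be arbitrary, and assume {\rm(A1)--(A3)} with $p=2$. There is a sequence $\lambda_N\to0$ with the following property. For every $T>0$, the empirical measures of $N$ particles in the fluid $F_{\lambda_N}$ are defined on $[0,T]$ for large $N$ and are relatively compact in $C([0,T];\mathcal P(\T^d))$. Each limit point is a weak solution of \eqref{ST} with $\mathbb S(A)=|A|^{m-2}A$ and initial datum $\rho_0$.
\end{cor}

Let us say what is not proved here. For the exact power law in dimension $d\ge3$, Theorem \ref{t:MF} and the uniqueness statement are unconditional only for $p$ near $2$, and $\eps_d$ is not explicit. We do not treat density-dependent viscosities. Finally, for Newtonian spheres, \cite{Hofer,Mech} cover regimes which (A2)--(A3) exclude, in particular an individual settling speed of order one.

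\subsubsection{Overview of the Proof}

The central estimate is Proposition \ref{p:Lip}. At each scale between $\ell$ and $1$, we compare $u_N$ with a $p$-Stokes field. The comparison domain is chosen so that a neighborhood of each particle lies entirely inside or entirely outside it, and no boundary layer appears. The rigidity of the particles then produces a relative error $\phi^{1/2}$ at each of the $O(\log N)$ scales. It follows that the average $\bar u_N$ of $u_N$ at a scale comparable to $\ell$ has a bounded strain rate. The separation constant only multiplies terms that vanish as $N\to\infty$, so the bound does not depend on it.

A second comparison, around a single particle, shows that the particles follow the flow of $\bar u_N$ up to a small fraction of $\ell$. This flow is bi-Lipschitz and volume preserving. It keeps the particles apart, and it transports $\rho_N^0$ into an approximate solution of \eqref{ST}. We conclude by compactness, or by an $\dot H^{-1}$ estimate when $p\le2$. The scheme of controlling the minimal distance together with the distance to a bounded density is that of \cite{Hauray,Hofer}.

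Theorem \ref{t:NU} comes from the Rayleigh-Taylor instability. The amplitude $a$ of a suitable perturbation obeys $\dot a\simeq a^{1/(p-1)}$, so it reaches a fixed size in a time independent of $a(0)$.

\subsection*{Notation}

\begin{itemize}
\item Integrals and norms are taken over $\T^d$ unless a domain is given, and $p'=p/(p-1)$.
\item $\W$ is the space of divergence-free fields in $W^{1,p}(\T^d)$, and $\W(U)$ is the subspace of those which vanish a.e. outside $U$.
\item The space $\mathcal P(\T^d)$ of probability measures carries the Wasserstein distance $W_1$. For mean-free $\theta$, we set $\|\theta\|_{\dot H^{-1}}=\|\nabla\Delta^{-1}\theta\|_{L^2}$. By duality, $W_1(\rho_1,\rho_2)\le\|\rho_1-\rho_2\|_{\dot H^{-1}}$.
\item $L^q_w$ is $L^q$ with its weak topology. The constants in $\lesssim$ and $\simeq$ depend on $d$ and $F$, and on further parameters where indicated.
\end{itemize}

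\section{Definition of Solutions}

Let $d<q<\infty$, so that the embedding $W^{1,p}\subset L^{q'}$ is compact. For $\rho\in L^q$, the functional
\[
J_\rho(v)=\int F(Dv)-\int\Big(\rho-\int\rho\Big)g\cdot v
\]
is strictly convex and coercive on $\W$ modulo constants, by (F1) and Korn's inequality. Following \cite{CL}, we call its mean-free minimizer $\Psi(\rho)$. Comparison with $v=0$ gives
\begin{equation}\label{energy}
\|D\Psi(\rho)\|_{L^p}^{p-1}\lesssim\|\rho\|_{L^q}.
\end{equation}

\begin{defi}
A \emph{weak solution} of \eqref{ST} on $[0,T]$ is a function $\rho\in C([0,T];L^q_w)$ with $\rho(0)=\rho_0$ such that $\partial_t\rho+\D(\rho u)=0$ in the sense of distributions, where $u(t)=\Psi(\rho(t))$. It is \emph{global} if this holds for every $T$.
\end{defi}

Weak continuity is no restriction: every distributional solution in $L^\infty(0,T;L^q)$ has a weakly continuous representative. For the power law, this is the notion of finite-dissipation solution used in \cite{CL}, with $\nu\equiv1$.

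We consider \eqref{ODE} on the open set $\mathcal O$ of configurations $z=(X_i,O_i)_i$ such that $|X_i-X_j|>4r$ for $i\ne j$. Maximal solutions exist by the Cauchy-Peano theorem and the next lemma. We do not need them to be unique.

\begin{lemma}\label{l:cont}
For fixed $N$, the map $z\mapsto u_N$ is continuous from $\mathcal O$ to $W^{1,p}$.
\end{lemma}

\begin{proof}
Let $J^z$ be the functional \eqref{micro}, $\K^z$ its admissible space and $u^z$ its minimizer. Let $z_n\to z$. The isometry carrying the $i$-th particle of $z$ to that of $z_n$ is the time-one map of a rigid field which tends to zero. By cutting off a skew-symmetric matrix potential of this field in $B(X_i,2r)$, we obtain volume preserving diffeomorphisms $\Theta_n\to{\rm Id}$ in $C^2$ which agree with these isometries on the balls $B(X_i,r)$.

The map $\Pi_nv=(\nabla\Theta_n\,v)\circ\Theta_n^{-1}$ is a bijection from $\K^z$ onto $\K^{z_n}$. By a change of variables and \eqref{growth}, $J^{z_n}(\Pi_nv)\to J^z(v)$ uniformly on bounded subsets of $W^{1,p}$. The fields $u^{z_n}$ are bounded in $W^{1,p}$, so $v_n=\Pi_n^{-1}u^{z_n}$ is a minimizing sequence for $J^z$, and $\int v_n\to0$. By \eqref{gap}, $v_n\to u^z$ in $W^{1,p}$. Hence $u^{z_n}=\Pi_nv_n\to u^z$.
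\end{proof}

\section{Regular Exponents}

\begin{proof}[Proof (of Proposition \ref{p:reg})]
For $d=2$, the inequality of Definition \ref{d:reg} is \cite[Theorem 3.8]{DKS}, applied to the function $t^p/p$.

For general $d$ we use a blow-up argument in the manner of Evans \cite{Evans}. By scaling and iteration, it suffices to find $\tau\in\,]0,1/4[$ such that $E(h,B_\tau)\le\frac12E(h,B_1)$ for all $p$ close to $2$ and all $p$-Stokes fields in $B_1$, where $B_s=B(0,s)$. Fix $\tau$ and suppose that this fails for some exponents $p_n\to2$ and fields $h_n$. The constants below depend only on $d$. Write $V_n$ for the map $V$ with exponent $p_n$, and $S_n(A)=|A|^{p_n-2}A$.

\step{STEP 1: normalization.} Define $A_n\in\M$ and $\lambda_n>0$ by
\[
V_n(A_n)=\fint_{B_1}V_n(Dh_n),\qquad(|A_n|+\lambda_n)^{p_n-2}\lambda_n^2=E(h_n,B_1)^2 .
\]
After multiplying $h_n$ by a constant, we may assume that $|A_n|+\lambda_n=1$, so that $E(h_n,B_1)=\lambda_n$. Set
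\[
w_n=\frac{h_n-A_nx}{\lambda_n},\qquad \mathcal S_n(B)=\frac{S_n(A_n+\lambda_nB)-S_n(A_n)}{\lambda_n}.
\]
Then $\int_{B_1}\mathcal S_n(Dw_n):D\varphi=0$ for all divergence-free $\varphi\in W_0^{1,p_n}(B_1)$. The number $|A_n|+\lambda_n|B|$ lies between $1$ and $|B|$, so \eqref{alg} gives
\begin{equation}\label{blow}
|\mathcal S_n(B)|\lesssim|B|+|B|^{p_n-1},\qquad\int_{B_1}\min\big\{|Dw_n|^2,|Dw_n|^{p_n}\big\}\lesssim1 .
\end{equation}
Along a subsequence, $\mathcal S_n\to{\rm Id}$ locally uniformly. This is clear if $\lambda_n$ has a positive limit. If $\lambda_n\to0$, then $|A_n|\to1$, and $\nabla S_n\to{\rm Id}$ uniformly near the unit sphere.

\step{STEP 2: the limit field.} Fix $k>2$ with $1-2/k<1/d$, so that $W^{1,k'}(B_1)\subset L^k(B_1)$ compactly. Subtract a rigid motion from $w_n$ as in \eqref{korn}. By \eqref{blow}, for large $n$, the sequence $w_n$ is bounded in $W^{1,k'}$ and $\mathcal S_n(Dw_n)$ is bounded in $L^{k'}$. Up to an extraction, $w_n\to w$ weakly in $W^{1,k'}$ and strongly in $L^k$. The difference $\mathcal S_n(Dw_n)-Dw_n$ tends to zero in measure, hence in $L^1$. Therefore $w$ solves the linear Stokes system. It is smooth, and $|\nabla^2w|\lesssim1$ in $B_{1/2}$.

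\step{STEP 3: strong convergence.} Let $0\le\chi\in C_c^\infty(B_{1/2})$ be equal to $1$ on $B_{1/4}$, and let $\mathcal B$ be the Bogovski\u\i{} operator of $B_1$. The field
\[
\varphi_n=\chi(w_n-w)-\mathcal B\big(\nabla\chi\cdot(w_n-w)\big)
\]
is an admissible test function for large $n$, and $D\varphi_n-\chi D(w_n-w)\to0$ in $L^k$. Hence $\int\chi\,\mathcal S_n(Dw_n):D(w_n-w)\to0$. By weak convergence, also $\int\chi\,\mathcal S_n(Dw):D(w_n-w)\to0$. Subtracting and using \eqref{alg}, we find
\[
\int_{B_{1/4}}\big|V_n(Dh_n)-V_n(A_n+\lambda_nDw)\big|^2=o(\lambda_n^2).
\]
On $B_\tau$, inequality \eqref{alg} and the convergence of $\mathcal S_n$ also give
\[
\big|V_n(A_n+\lambda_nDw)-V_n(A_n+\lambda_nDw(0))\big|^2\lesssim\lambda_n^2\big(\tau^2+o(1)\big).
\]
Thus $\frac12\le\limsup E(h_n,B_\tau)/\lambda_n\lesssim\tau$, which is false for $\tau$ small.
\end{proof}

If $p$ is regular, the differences between the means of $V(Dh)$ on successive dyadic balls form a convergent geometric series. Every $p$-Stokes field in $B(x,s)$ therefore satisfies
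\begin{equation}\label{pLip}
\fint_{B(x,s')}|Dh|^p\lesssim\fint_{B(x,s)}|Dh|^p\qquad\text{for }0<s'\le s .
\end{equation}

\section{\textsl{A Priori} Estimates for the Strain Rate}

In this section $p$ is regular. Let $0<4r\le\delta$. Consider a finite, possibly empty, family of disjoint balls $B_i=B(x_i,\delta)$ and measurable sets $P_i\subset B(x_i,r)$. Let $\K$ be the space of all $v\in\W$ such that $Dv=0$ a.e. in every $P_i$.

\begin{prop}\label{p:Lip}
Let $M\ge0$ and $\beta>0$. There are $s_*\in\,]0,1/4]$ and $\eps_*>0$, depending only on $d,F,M,\beta$, with the following property. Let $x\in\T^d$, $3\delta\le s_0\le s_*$ and $\kappa\ge0$, and let $f$ be a linear form on $\W$. Assume that
\begin{gather}
|f(w)|\le(Ms^\beta+\kappa)\,s^{d/p'}\|Dw\|_{L^p}\qquad\text{for }\delta\le s\le s_0\text{ and }w\in\W(B(x,s)),\label{force}\\
\big((r/\delta)^d+\kappa\big)\log^2\delta\le\eps_* .\label{small}
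\end{gather}
If $u\in\K$ minimizes $\int F(Dv)-f(v)$ among the $v\in\K$ with $v-u\in\W(B(x,s_0))$, then
\[
\sup_{\delta\le s\le s_0}\fint_{B(x,s)}|Du|^p\lesssim1+\fint_{B(x,s_0)}|Du|^p .
\]
\end{prop}

\begin{proof}
We set $e(s)=E(u,B(x,s))$ and
\[
\bar V(s)=\fint_{B(x,s)}V(Du),\qquad\omega(s)^2=\Big(\frac r\delta\Big)^d+\kappa+Ms^\beta,\qquad\Lambda^2=1+\sup_{\delta\le s\le s_0}\fint_{B(x,s)}|Du|^p .
\]
Note that $\Lambda$ is finite, and that $\fint_{B(x,s)}|Du|^p=|\bar V(s)|^2+e(s)^2$.

\step{STEP 1: a competitor.} Fix $s\in[3\delta,s_0]$. Let $I$ be the set of indices $i$ such that $B_i$ meets $B(x,s/3)$, and let
\[
U=B(x,s/3)\cup\bigcup_{i\in I}B_i\ \subset B(x,s).
\]
The balls $B_i$ with $i\notin I$ do not meet $U$. Let $h$ minimize $\int|Dv|^p$ in $u+\W(U)$. It is a $p$-Stokes field in every ball contained in $U$, and $\int_U|Dh|^p\le\int_U|Du|^p\lesssim s^d\Lambda^2$.

For each $i\in I$, modify $h$ in $B(x_i,2r)$ by Lemma \ref{l:rigid}. This gives $\tilde h\in\K$ with $\tilde h-u\in\W(U)$. Let $Z$ be the union of the balls $B(x_i,2r)$, $i\in I$. Applying \eqref{pLip} in each $B_i$, we get
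\[
\int_Z\big(1+|D\tilde h|^p\big)\lesssim\int_Z\big(1+|Dh|^p\big)\lesssim\Big(\frac r\delta\Big)^d\sum_{i\in I}\int_{B_i}\big(1+|Dh|^p\big)\lesssim\Big(\frac r\delta\Big)^ds^d\Lambda^2 .
\]
In particular $\|D(u-\tilde h)\|_{L^p}\lesssim s^{d/p}\Lambda^{2/p}\le s^{d/p}\Lambda^2$. By the minimality of $u$, \eqref{growth} and \eqref{force},
\begin{equation}\label{comp1}
\int_U\big(F(Du)-F(Dh)\big)\le\int_ZF(D\tilde h)+f(u-\tilde h)\lesssim\omega(s)^2s^d\Lambda^2 .
\end{equation}

\step{STEP 2: decay of the excess.} Define $A\in\M$ by $V(A)=\bar V(s)$, and let $G_A$ be as in Lemma \ref{l:G}. We apply \eqref{gap} to the minimizer $h$ and use $\int_UD(u-h)=0$:
\begin{align*}
\int_U|V(Du)-V(Dh)|^2&\lesssim\frac\nu p\int_U\big(|Du|^p-|Dh|^p\big)\\
&=\int_U\big(F(Du)-F(Dh)\big)+\int_U\big(G_A(Dh)-G_A(Du)\big).
\end{align*}
By Lemma \ref{l:G}, the last integrand is at most
\[
2\eps|V(Du)-V(Dh)|^2+3\eps|V(Du)-\bar V(s)|^2+2C_\eps\mathbf 1_{|\bar V(s)|\le C_\eps}.
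\]
For $\eps$ small the first term can be absorbed, and \eqref{comp1} yields
\[
Y^2:=s^{-d}\int_U|V(Du)-V(Dh)|^2\lesssim\eps\,e(s)^2+C_\eps\mathbf 1_{|\bar V(s)|\le C_\eps}+\omega(s)^2\Lambda^2 .
\]
For $\tau\le1/3$, Definition \ref{d:reg} applied to $h$ in $B(x,s/3)$ and the triangle inequality give $e(\tau s)\lesssim\tau^\alpha e(s)+\tau^{-d/2}Y$. We fix first $\tau$ and then $\eps$, depending only on $d$ and $F$, so that
\begin{equation}\label{decay}
e(\tau s)\le\tfrac12e(s)+C_1\mathbf 1_{|\bar V(s)|\le C_1}+C_1\omega(s)\Lambda\qquad\text{for }3\delta\le s\le s_0,
\end{equation}
with $C_1=C_1(d,F)$.

\step{STEP 3: iteration.} Let $s_k=\tau^ks_0$, and let $n\lesssim|\log\delta|$ be the first index with $s_n<3\delta$. Write $e_k=e(s_k)$ and $\bar V_k=\bar V(s_k)$, and set
\[
\bar\omega=\sum_{k<n}\omega(s_k),\qquad H=1+|\bar V_0|+e_0+\bar\omega\Lambda .
\]
By \eqref{decay}, $e_k\lesssim H$ for all $k\le n$. We also have $|\bar V_{k+1}-\bar V_k|\lesssim e_k$.

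Given $k\le n$, let $j\le k$ be the smallest index such that $|\bar V_i|>C_1$ whenever $j\le i<k$. Either $j=0$ or $|\bar V_{j-1}|\le C_1$, and in both cases $|\bar V_j|\lesssim H$. For $j\le i<k$ the middle term in \eqref{decay} vanishes at $s=s_i$, so that
\[
\sum_{i=j}^ke_i\le2e_j+2C_1\bar\omega\Lambda\lesssim H .
\]
Hence $|\bar V_k|+e_k\lesssim H$. For every $s\in[\delta,s_0]$ there is $k\le n$ with $s\le s_k\le s/\tau$. We conclude that
\[
\Lambda\le C_2\big(1+|\bar V_0|+e_0+\bar\omega\Lambda\big),\qquad C_2=C_2(d,F).
\]
Finally, \eqref{small} gives $\bar\omega\lesssim\eps_*^{1/2}+M^{1/2}s_*^{\beta/2}/(1-\tau^{\beta/2})$. It remains to choose $\eps_*$ and $s_*$ so that $C_2\bar\omega\le1/2$.
\end{proof}

Body forces satisfy \eqref{force}. Indeed, if $d<q\le\infty$, $s\le1/4$ and $w\in\W(B(x,s))$, the inequalities of H\"older, Sobolev and Korn give
\begin{equation}\label{body}
\Big|\int\Big(\rho-\int\rho\Big)g\cdot w\Big|\lesssim\|\rho\|_{L^q}s^{1-d/q}\|\nabla w\|_{L^1}\lesssim\|\rho\|_{L^q}s^{1-d/q}s^{d/p'}\|Dw\|_{L^p}.
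\end{equation}

\begin{cor}\label{c:Lip}
\begin{enumerate}[(i)]
\item If $q>d$ and $\|\rho\|_{L^q}\le M$, then $\|D\Psi(\rho)\|_{L^\infty}\le C(d,F,q,M)$.
\item Let $s_0$ be small enough, depending on $d$ and $F$. If $h\in\W$ minimizes $\int F(Dv)$ in $h+\W(B(x,s_0))$, then $\fint_{B(x,s)}|Dh|^p\lesssim1+\fint_{B(x,s_0)}|Dh|^p$ for all $s\le s_0$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition \ref{p:Lip} with no particles, $\kappa=0$ and $r=\delta^2$, and let $\delta\to0$. For (i), take $s_0=s_*$ and use \eqref{body}, \eqref{energy} and Lebesgue's differentiation theorem. For (ii), take $f=0$.
\end{proof}

\section{Well-Posedness for the Limit System}

Let $u_k=\Psi(\rho_k)$ for $k=1,2$. Adding the inequalities \eqref{gap} for $J_{\rho_1}$ and $J_{\rho_2}$ gives
\begin{equation}\label{mono}
\int|V(Du_1)-V(Du_2)|^2\lesssim\int(\rho_1-\rho_2)\,g\cdot(u_1-u_2).
\end{equation}
In view of \eqref{energy} and of the compact embedding $W^{1,p}\subset L^{q'}$, the map $\Psi$ is therefore continuous from bounded subsets of $L^q_w$ to $W^{1,p}$. This holds for every $p>1$, as does the next lemma.

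\begin{lemma}\label{l:compact}
Let $\rho_n\in C([0,T];L^q_w)$ solve $\partial_t\rho_n+\D(\rho_nu_n)=0$. Assume that $\rho_n$ is bounded in $L^\infty(0,T;L^q)$ and $u_n$ is bounded in $L^\infty(0,T;L^{q'})$. Up to an extraction,
\[
\rho_n\to\rho\quad\text{in }C([0,T];L^q_w),\qquad\Psi(\rho_n)\to\Psi(\rho)\quad\text{in }C([0,T];W^{1,p}).
\]
If in addition $u_n(t)-\Psi(\rho_n(t))\to0$ in $L^{q'}$ for a.e. $t$, then $\rho$ is a weak solution.
\end{lemma}

\begin{proof}
The functions $t\mapsto\int\rho_n\varphi$ are uniformly Lipschitz for each smooth $\varphi$, so Ascoli's theorem gives the first convergence. The second follows because $\Psi$ is uniformly continuous on the balls of $L^q_w$, which are compact and metrizable. Under the last assumption, $u_n(t)\to\Psi(\rho(t))$ strongly in $L^{q'}$. We can then pass to the limit in $\rho_nu_n$, using dominated convergence in time.
\end{proof}

The following stability estimate uses the stress-energy identity familiar from Coulomb flows (see \cite{Serfaty}). Its advantage here is that it only involves the symmetric gradient.

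\begin{lemma}\label{l:stab}
Let $p$ be regular and let $\rho_1$ be a weak solution with velocity $u_1$. Let $\rho_2\in C([0,T];L^q_w)$ have the same mean and solve $\partial_t\rho_2+\D(\rho_2u_2)=0$ for a bounded field $u_2$. Set $\theta=\rho_1-\rho_2$.
\begin{enumerate}[(i)]
\item If $u_2=u_1$ and $\theta(0)=0$, then $\theta=0$.
\item If $p\le2$, then
\[
\|\theta(t)\|_{\dot H^{-1}}\le e^{Ct}\Big(\|\theta(0)\|_{\dot H^{-1}}+\int_0^t\big\|\rho_2\big(u_2-\Psi(\rho_2)\big)\big\|_{L^2}\Big),
\]
where $C$ depends only on $d,F,q$ and a bound for $\rho_1,\rho_2$ in $L^\infty(0,T;L^q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary \ref{c:Lip}, $|Du_1|\le L$ for some $L$. By Korn's inequality, $u_1$ is bounded in $W^{1,k}$ for all $k<\infty$. Write $\theta=-\Delta\psi$, so that $\psi\in L^\infty(0,T;H^2)$. We have
\[
\partial_t\theta=-\D\big(\theta u_1+\rho_2(u_1-u_2)\big)\in L^\infty(0,T;\dot H^{-1}).
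\]
Since $\D u_1=0$, integration by parts gives $\int\theta\,u_1\cdot\nabla\psi=\int Du_1:\nabla\psi\otimes\nabla\psi$. Therefore
\[
\frac12\frac{\rm d}{{\rm d}t}\|\theta\|_{\dot H^{-1}}^2\le L\|\theta\|_{\dot H^{-1}}^2+\|\rho_2(u_1-u_2)\|_{L^2}\|\theta\|_{\dot H^{-1}} .
\]
This proves (i). For (ii), let $w=\Psi(\rho_1)-\Psi(\rho_2)$. Both strain rates are bounded and $p\le2$, so the left-hand side of \eqref{mono} controls $\|Dw\|_{L^2}^2$, by \eqref{alg}. Thus $\|w\|_{H^1}\le C\|\theta\|_{\dot H^{-1}}$. As $q>d$, we have $H^1\subset L^{2q/(q-2)}$, and so $\|\rho_2w\|_{L^2}\le C\|\theta\|_{\dot H^{-1}}$. Gr\"onwall's lemma concludes the proof.
\end{proof}

We will also use an elementary fact. If $v$ is a $C^1$ field on $\R^d$ with $|Dv|\le L$, then
\begin{equation}\label{OSL}
\big|\big(v(x)-v(y)\big)\cdot(x-y)\big|\le L|x-y|^2 .
\end{equation}
The flow of a time-dependent periodic field with this bound is thus $e^{Lt}$-bi-Lipschitz, on $\R^d$ and on $\T^d$.

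\begin{proof}[Proof (of Theorem \ref{t:WP})]
(i) Let $(\eta_n)$ be mollifiers. Starting from $\rho_0$, define $\rho_n$ on the successive intervals $[\frac jn,\frac{j+1}n]$ by transport along the smooth divergence-free field $u_n=\eta_n*\Psi(\rho_n(j/n))$. All Lebesgue norms are preserved, so the first part of Lemma \ref{l:compact} applies. Since $\Psi(\rho_n)$ converges uniformly to a continuous function of time, $u_n(t)-\Psi(\rho_n(t))\to0$ in $W^{1,p}$. A diagonal extraction gives a global weak solution, and the norm inequalities follow by lower semicontinuity.

(ii) On $[0,T]$, Corollary \ref{c:Lip} gives $|Du|\le L$, with $L$ determined by $\sup_{t\le T}\|\rho(t)\|_{L^q}$. In particular $\eta_n*u\to u$ uniformly. The flows of $\eta_n*u$ are volume preserving and $e^{Lt}$-bi-Lipschitz. By Ascoli's theorem, a subsequence converges to a flow $\Phi_t$ of $u$ with the same properties. This flow is unique, since $u$ inherits \eqref{OSL}. Lemma \ref{l:stab} (i) gives $\rho(t)=\rho_0\circ\Phi_t^{-1}$. Hence $\|\rho(t)\|_{L^q}=\|\rho_0\|_{L^q}$, and $L$ has the stated dependence.

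(iii) This is Lemma \ref{l:stab} (ii) with $u_2=\Psi(\rho_2)$.
\end{proof}

\section{Non-Uniqueness for Shear-Thickening Fluids}

The proof of Theorem \ref{t:NU} uses no regularity theory. It rests on the almost monotonicity of a Rayleigh quotient. For exact monotonicity along homogeneous doubly nonlinear flows, see \cite{HL}.

\begin{proof}[Proof (of Theorem \ref{t:NU})]
Constants may depend on $d$, $p$ and $\varrho$. Let $\W_0$ be the space of mean-free fields in $\W$, with the norm $\|w\|=\|Dw\|_{L^p}$. If $u=\Psi(\rho)$, the Euler-Lagrange equation gives
\begin{equation}\label{EL}
\int\rho\,g\cdot u=\|u\|^p,\qquad\int\rho\,g\cdot w\le\|u\|^{p-1}\|w\|\quad\text{for all }w\in\W_0 .
\end{equation}

\step{STEP 1: an unstable direction.} For $w\in\W_0$, the horizontal average of $w_d$ does not depend on $x_d$, so it vanishes. Hence $\int\rho_0\,g\cdot w=0$, and $\Psi(\rho_0)=0$. The bilinear form
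\[
Q(v,w)=\int\rho_0\,v\cdot\nabla(g\cdot w)
\]
is bounded on $\W_0$. It is symmetric, because $Q(v,w)=\langle\partial_d\rho_0,v_dw_d\rangle$ for smooth fields.

As $\varrho'\ne0$, there is a smooth $\psi$ with $\langle\varrho',\psi\rangle>0$. Adding a constant to $\psi$ does not change this number, so we may assume that $\psi=\chi^2$ with $\chi$ smooth. Let $\zeta\in\W_0$ be a multiple of
\[
2\pi\chi(x_d)\cos(2\pi x_1)\,e_d-\chi'(x_d)\sin(2\pi x_1)\,e_1
\]
with $\|\zeta\|=1$. Then $2\lambda:=Q(\zeta,\zeta)>0$.

\step{STEP 2: perturbed solutions.} Let $\eps>0$ be small. For $-\eps\le t\le0$, let $\rho$ be transported by $u=\zeta$, starting from $\rho(-\eps)=\rho_0$. For $t\ge0$, continue with a solution given by Theorem \ref{t:WP} (i). Set
\[
\xi(t)=\int_{-\eps}^tu,\qquad a(t)=\int_{-\eps}^t\|u\|,\qquad H(t)=Q\big(\xi(t),\xi(t)\big).
\]
Then $\|\xi\|\le a$, $a(0)=\eps$ and $H(0)=2\lambda\eps^2$. We only consider times at which $a\le1$.

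The mollification $\rho_0^\eta$ of $\rho_0$ at scale $\eta$ satisfies $\|\rho_0-\rho_0^\eta\|_{L^1}\lesssim\eta$ and $\|\nabla\rho_0^\eta\|_{L^\infty}\lesssim1/\eta$. Using $\|\rho(t)\|_{L^2}\le\|\rho_0\|_{L^2}$ and testing the transport equation with $\rho_0^\eta$, we get
\[
\|\rho(t)-\rho_0\|_{L^2}^2\le2\int\rho_0\big(\rho_0-\rho(t)\big)\lesssim\eta+\frac{a(t)}\eta .
\]
Take $\eta=a^{1/2}$. Since $\rho$ is bounded, $\|\rho(t)-\rho_0\|_{L^{p/(p-2)}}\lesssim a(t)^\vartheta$ with $\vartheta=\min\{\frac14,\frac{p-2}{2p}\}$. Now test the transport equation with $g\cdot w$, where $w\in\W_0$. H\"older's inequality gives
\begin{equation}\label{lin}
\Big|\int\rho(t)\,g\cdot w-Q(\xi(t),w)\Big|=\Big|\int_{-\eps}^t\!\int(\rho-\rho_0)\,u\cdot\nabla(g\cdot w)\Big|\lesssim a(t)^{1+\vartheta}\|w\| .
\end{equation}

\step{STEP 3: growth.} For $t\ge0$, the functions $a$ and $H$ are $C^1$, and $\dot a=\|u\|$. We combine \eqref{EL} and \eqref{lin}, first with $w=u$ and then with $w=\xi$:
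\[
\dot a^{p-1}\le Ca,\qquad\dot H=2Q(\xi,u)\ge2\dot a^p-Ca^{1+\vartheta}\dot a,\qquad a\,\dot a^{p-1}\ge H-Ca^{2+\vartheta}.
\]
The last two inequalities imply
\[
\frac{\rm d}{{\rm d}t}\frac H{a^2}\ge-Ca^{\vartheta-1}\dot a,\qquad\text{hence}\qquad\frac H{a^2}\ge2\lambda-Ca^\vartheta .
\]
There is thus $a_*>0$, independent of $\eps$, such that $\lambda a\le\dot a^{p-1}\le Ca$ as long as $a\le a_*$. With $k=\frac{p-2}{p-1}>0$, this means that $\frac{\rm d}{{\rm d}t}a^k\simeq1$. For $\eps\le a_*/2$, we deduce that $a\le a_*$ on an interval $[0,T_*]$ independent of $\eps$, and that on this interval
\[
\|u(t)\|\simeq a(t)^{\frac1{p-1}}\simeq(\eps^k+t)^{\frac1{p-2}} .
\]
As $\eps\to0$, $\rho(0)\to\rho_0$ in $L^2$. Lemma \ref{l:compact} provides a global weak solution with datum $\rho_0$. The velocities converge strongly in $W^{1,p}$, so the estimate passes to the limit.
\end{proof}

\begin{rmk}\label{r:extraction}
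Let $p>2$ be regular, and let $\rho_0$ as above be the limit of configurations satisfying (A1)--(A3). Move the barycenters along $\zeta$ during a time $\eps$. By Theorem \ref{t:MF}, a subsequence of the resulting particle systems converges to a weak solution. This solution preserves Lebesgue norms by Theorem \ref{t:WP} (ii), so Steps 2 and 3 apply to it. A diagonal extraction gives configurations with $\mu_N(0)\rightharpoonup\rho_0$ whose limit is not at rest. This limit is not invariant under all horizontal translations, since $\Psi$ vanishes on stratified densities. Translating every second configuration produces a sequence with one initial density and two different limit points.
\end{rmk}

\section{Velocities of the Particles}

We now assume the hypotheses of Theorem \ref{t:MF}, and study \eqref{micro} at a fixed time. Set $\sigma=\ell(\ell/r)^{b/p}$. Then $\sigma^p=\ell^{p-1}(N\phi^b)^{-1/d}$, so that by (A3)
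\begin{equation}\label{sigma}
\ell\le\sigma\quad\text{for large }N,\qquad\sigma^{p'}=o(\ell).
\end{equation}

\begin{defi}
Let $K\ge1$ and $\delta=\ell/K$. A configuration, together with disjoint measurable sets $\Omega_i$ of volume $|B(0,c_0\ell)|$, is \emph{$K$-admissible} if
\[
|X_i-X_j|\ge2\delta\quad\text{for }i\ne j,\qquad\Omega_i\subset B(X_i,K\ell)\quad\text{for all }i .
\]
We then set $B_i=B(X_i,\delta)$ and
\[
\bar\rho_N=\frac1N\sum_i\frac{\mathbf 1_{\Omega_i}}{|\Omega_i|},\qquad\bar u_N(x)=\fint_{B(x,\delta)}u_N .
\]
\end{defi}

The probability density $\bar\rho_N$ is bounded by $1/|B(0,c_0)|$, whatever the value of $K$.

\begin{prop}\label{p:static}
There is $L=L(d,F,c_0,b)$, independent of $K$, such that for $N\ge N(K)$ every $K$-admissible configuration satisfies
\begin{equation}\label{static1}
\|D\bar u_N\|_{L^\infty}\le L,\qquad|U_i-\bar u_N(X_i)|\le L\delta\quad\text{for all }i,
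\end{equation}
and
\begin{equation}\label{static2}
\|u_N-\Psi(\bar\rho_N)\|_{W^{1,p}}+\|\bar u_N-\Psi(\bar\rho_N)\|_{L^2}\le C_K\begin{cases}\phi^{1/2}+\sigma&\text{if }p\le2,\\(\phi+\sigma)^{1/p}&\text{if }p>2.\end{cases}
\end{equation}
\end{prop}

\begin{proof}
We drop the index $N$ from $u_N$, $\bar u_N$ and $\bar\rho_N$. The constants in $\lesssim$ depend only on $d,F,c_0,b$, while $C_K$ may also depend on $K$. We take $N$ large, and in particular $4r\le\delta$.

\step{STEP 1: averages on a particle.} Let $\mathcal D$ be the set of radii $2^{-j}\delta\ge r$, $j\ge0$. A rigid motion has the same average on $P_i$ as on any ball centered at $X_i$. Applying \eqref{korn} on each ball $B(X_i,s)$ and using (A1), we get for all $w\in W^{1,p}$
\begin{equation}\label{tele}
\Big|\fint_{P_i}w-\fint_{B_i}w\Big|\lesssim\sum_{s\in\mathcal D}s\Big(\fint_{B(X_i,s)}|Dw|^p\Big)^{1/p}.
\end{equation}
Since $s\le\ell$, $b\ge d-p$ and $b>0$, we also have
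\begin{equation}\label{sum}
\sum_{s\in\mathcal D}s^{1-d/p}\le\ell^{1-d/p}\sum_{s\in\mathcal D}(\ell/s)^{b/p}\lesssim N^{1/p}\sigma .
\end{equation}

\step{STEP 2: the strain rate.} Decompose the force as
\[
f_N(w)=\int(\bar\rho-1)\,g\cdot w+\mathcal R(w),\qquad\mathcal R(w)=\frac1N\sum_ig\cdot\Big(\fint_{P_i}w-\fint_{\Omega_i}w\Big).
\]
By \eqref{tele}, \eqref{sum} and Poincar\'e's inequality in $B(X_i,K\ell)$,
\[
\Big|\fint_{P_i}w-\fint_{\Omega_i}w\Big|\le C_KN^{1/p}\sigma\|\nabla w\|_{L^p(B(X_i,K\ell))}.
\]
Each point lies in at most $C_K$ of the balls $B(X_i,K\ell)$, and at most $C_KNs^d$ of them meet a given ball of radius $s\ge\delta$. The inequalities of H\"older and Korn therefore give
\begin{equation}\label{R}
\begin{aligned}
|\mathcal R(w)|&\le C_K\sigma\|Dw\|_{L^p}&&\text{for }w\in\W,\\
|\mathcal R(w)|&\le C_K\sigma s^{d/p'}\|Dw\|_{L^p}&&\text{for }w\in\W(B(x,s)),\ s\ge\delta .
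\end{aligned}
\end{equation}
Once $C_K\sigma\le1$, comparison with $v=0$ gives $\|Du\|_{L^p}\lesssim1$. By \eqref{body} and \eqref{R}, the form $f_N$ satisfies \eqref{force} with $\beta=1$, $M\lesssim1$ and $\kappa=C_K\sigma$. Moreover $(r/\delta)^d=K^d\phi$, so \eqref{small} holds for $N\ge N(K)$, by (A3) and \eqref{sigma}. Proposition \ref{p:Lip}, with $s_0=s_*$, yields
\begin{equation}\label{meso}
\fint_{B(x,\delta)}|Du|^p\lesssim1\qquad\text{for all }x\in\T^d .
\end{equation}
This proves the first inequality in \eqref{static1}.

\step{STEP 3: the velocity of one particle.} Fix $i$ and set $y=\delta+|U_i-\bar u(X_i)|$. Let $h$ minimize $\int F(Dv)$ in $u+\W(B_i)$. By \eqref{meso} and \eqref{growth}, $\fint_{B_i}|Dh|^p\lesssim1$. Let $\tilde h$ be obtained from $h$ by Lemma \ref{l:rigid} in $B(X_i,2r)$. Corollary \ref{c:Lip} (ii) gives
\begin{equation}\label{hb}
\fint_{B(X_i,s)}\big(|Dh|^p+|D\tilde h|^p\big)\lesssim1\qquad\text{for }r\le s\le\delta .
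\end{equation}
The field $w=u-\tilde h$ is divergence-free and vanishes outside $B_i$, so its integral is zero. Applying \eqref{tele} to $\tilde h$, we find
\[
f_N(w)=\frac1N\,g\cdot\Big(\fint_{P_i}w-\fint_{B_i}w\Big)\lesssim\frac yN .
\]
We use \eqref{gap} for $h$, and then the minimality of $u$ against $\tilde h$:
\[
\int_{B_i}|V(Du)-V(Dh)|^2\lesssim\int_{B_i}\big(F(Du)-F(Dh)\big)\le\int_{B(X_i,2r)}F(D\tilde h)+f_N(w)\lesssim r^d+\frac yN .
\]
Together with \eqref{hb}, this shows that $\fint_{B(X_i,s)}|Du|^p\lesssim1+y/(Ns^d)$ for $r\le s\le\delta$. Now \eqref{tele} applied to $u$ and \eqref{sum} give
\[
y\lesssim\delta+\sigma y^{1/p}.
\]
By Young's inequality, $y\lesssim\delta+\sigma^{p'}$. By \eqref{sigma}, $\sigma^{p'}\le\delta$ for $N\ge N(K)$. This completes the proof of \eqref{static1}.

\step{STEP 4: consistency.} Let $v=\Psi(\bar\rho)$, so that $\|Dv\|_{L^\infty}\lesssim1$ by Corollary \ref{c:Lip}. Apply Lemma \ref{l:rigid} to $v$ around every particle. The resulting field $\tilde v$ is admissible in \eqref{micro}, and it differs from $v$ on a set of measure $\lesssim\phi$. It satisfies
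\[
\|D(\tilde v-v)\|_{L^p}^p+\|\tilde v-v\|_{L^1}\lesssim\phi,\qquad\text{hence}\qquad J_{\bar\rho}(\tilde v)-J_{\bar\rho}(v)\lesssim\phi .
\]
The minimality of $u$ reads $J_{\bar\rho}(u)\le J_{\bar\rho}(\tilde v)+\mathcal R(u-\tilde v)$. By \eqref{gap} and \eqref{R},
\begin{equation}\label{Z}
Y^2:=\int|V(Du)-V(Dv)|^2\lesssim\phi+C_K\sigma\big(\|D(u-v)\|_{L^p}+\phi^{1/p}\big).
\end{equation}
Let $\bar v(x)=\fint_{B(x,\delta)}v$. We have $\|\bar v-v\|_{L^2}\lesssim\delta\le\sigma$, so it suffices to estimate $\|D(u-v)\|_{L^p}$ and $\|\bar u-\bar v\|_{L^2}$.

If $p>2$, then $\|D(u-v)\|^p_{L^p}\lesssim Y^2\le C_K(\phi+\sigma)$ by \eqref{alg}. Moreover $\|\bar u-\bar v\|_{L^2}\le\|u-v\|_{L^2}\lesssim\|D(u-v)\|_{L^p}$.

If $p\le2$, then \eqref{alg} gives
\begin{equation}\label{ptw}
|D(u-v)|\lesssim|V(Du)-V(Dv)|\,\big(|Du|+|Dv|\big)^{\frac{2-p}2}.
\end{equation}
H\"older's inequality yields $\|D(u-v)\|_{L^p}\lesssim Y$, and so $Y\le C_K(\phi^{1/2}+\sigma)$ by \eqref{Z}. Next, average \eqref{ptw} on $B(x,\delta)$. The Cauchy-Schwarz inequality, \eqref{meso} and $2-p\le p$ give
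\[
|D(\bar u-\bar v)(x)|^2\lesssim\fint_{B(x,\delta)}|V(Du)-V(Dv)|^2 .
\]
Integrating in $x$ and using Korn's inequality, we obtain $\|\bar u-\bar v\|_{L^2}\lesssim Y$.
\end{proof}

\section{End of the Proof of Theorem \ref{t:MF}}

Let $L$ be given by Proposition \ref{p:static}, and fix $T>0$. Since $L$ does not depend on $K$, we may choose
\[
K>\max\big\{(c_0+1)e^{LT},\ 2e^{2LT}/c_0\big\},\qquad\delta=\ell/K .
\]
Let $N\ge N(K)$, and consider a maximal solution of \eqref{ODE}, defined on $[0,T_N[$.

\step{STEP 1: propagation of the separation.} By Lemma \ref{l:cont}, the divergence-free field $\bar u_N$ is continuous in time with values in $C^1$. Let $\Phi_t$ be its flow, and set $\Omega_i(t)=\Phi_t\big(B(X_i(0),c_0\ell)\big)$. These sets are disjoint and have the required volume, and the configuration is $K$-admissible at time $0$.

Suppose that it is $K$-admissible on $[0,t]$, with $t\le T$. By \eqref{static1}, \eqref{OSL} and Gr\"onwall's lemma, for all $x,x'$,
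\[
|\Phi_t(x)-X_i(t)|\le e^{Lt}\big(|x-X_i(0)|+\delta\big),\qquad|\Phi_t(x)-\Phi_t(x')|\ge e^{-Lt}|x-x'| .
\]
Consequently $\Omega_i(t)\subset B\big(X_i(t),(c_0+1)e^{LT}\ell\big)$, and for $i\ne j$,
\[
|X_i(t)-X_j(t)|\ge2c_0\ell e^{-Lt}-2\delta e^{Lt}\ge c_0\ell e^{-Lt}\ge c_0\ell e^{-LT}>2\delta .
\]
Both conditions of $K$-admissibility are strictly improved. By continuity, they hold for all $t\le T$ with $t<T_N$. The solution thus stays in a compact subset of $\mathcal O$, so $T_N>T$, and \eqref{dmin} holds.

\step{STEP 2: passage to the limit.} The density $\bar\rho_N(t)$ associated with the sets $\Omega_i(t)$ is $\rho_N^0\circ\Phi_t^{-1}$. It is uniformly bounded, and
\[
\partial_t\bar\rho_N+\D(\bar\rho_N\bar u_N)=0,\qquad W_1\big(\mu_N(t),\bar\rho_N(t)\big)\le K\ell .
\]
By \eqref{static2}, Lemma \ref{l:compact} applies to $(\bar\rho_N,\bar u_N)$ with $q=d+1$, and $u_N-\Psi(\bar\rho_N)\to0$ in $C([0,T];W^{1,p})$. This proves (i).

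If $p\le2$, let $\rho$ be the unique solution with datum $\rho_0$. Lemma \ref{l:stab}, with $(\rho_2,u_2)=(\bar\rho_N,\bar u_N)$, and \eqref{static2} give
\[
\sup_{t\le T}\|\bar\rho_N(t)-\rho(t)\|_{\dot H^{-1}}\le C_T\big(\|\rho_N^0-\rho_0\|_{\dot H^{-1}}+\phi^{1/2}+\sigma\big).
\]
Since $\ell\le\sigma\le\ell^{1/p'}=N^{-\frac{p-1}{dp}}$ for large $N$, (ii) follows. \qed

\begin{proof}[Proof (of Corollary \ref{c:all})]
Let $(\rho_\lambda,u_\lambda)$ be the unique solution of \eqref{ST} for the law $F_\lambda$ and the datum $\rho_0$. By Theorem \ref{t:MF}, there is an increasing sequence $(N_k)$ such that, for $N\ge N_k$, the particle system in the fluid $F_{1/k}$ exists on $[0,k]$ and satisfies $W_1(\mu_N,\rho_{1/k})\le1/k$ there. Set $\lambda_N=1/k$ for $N_k\le N<N_{k+1}$. It remains to study $\rho_\lambda$ as $\lambda\to0$.

Let $\bar m=\min\{m,2\}$. We have $F_\lambda(A)\ge(|A|^{\bar m}-1)/\bar m$, and the $\rho_\lambda$ are uniformly bounded. Hence $u_\lambda$ is bounded in $L^\infty(0,T;W^{1,\bar m})$. By Ascoli's theorem, every sequence $\lambda\to0$ has a subsequence along which $\rho_\lambda\to\rho$ in $C([0,T];L^{d+1}_w)$.

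Fix $t$, and let $u$ be a weak limit point of $u_\lambda(t)$ in $W^{1,\bar m}$. For a bounded matrix field $B$, convexity gives
\[
\int F_\lambda(Du_\lambda)\ge\int\big(F_\lambda(B)+\mathbb S_\lambda(B):(Du_\lambda-B)\big).
\]
Take $B=Du\,\mathbf 1_{|Du|\le j}$, and let $\lambda\to0$ and then $j\to\infty$. We obtain $\liminf\int F_\lambda(Du_\lambda)\ge\frac1m\int|Du|^m$. On the other hand, $\int F_\lambda(Dv)\to\frac1m\int|Dv|^m$ for smooth $v$. Therefore $u$ minimizes $J_{\rho(t)}$ for the power law with exponent $m$. This minimizer is unique, so $u_\lambda(t)$ converges to it along the whole subsequence, strongly in $L^1$. We can now pass to the limit in the transport equation as in Lemma \ref{l:compact}.
\end{proof}

\section{Appendix: Tools from Convex Analysis and PDEs}

\subsection{Convexity Inequalities}

Let $S(A)=|A|^{p-2}A$. The following inequalities are classical (see \cite{DE}), with constants that are locally uniform in $p\in\,]1,\infty[$:
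\begin{equation}\label{alg}
\begin{gathered}
\big(S(A)-S(B)\big):(A-B)\simeq|V(A)-V(B)|^2\simeq(|A|+|B|)^{p-2}|A-B|^2,\\
|S(A)-S(B)|\lesssim(|A|+|B|)^{p-2}|A-B| .
\end{gathered}
\end{equation}
Integrating the first one along the segment $[A,B]$ and using (F1), we get
\[
\tfrac12F(A)+\tfrac12F(B)-F\big(\tfrac{A+B}2\big)\gtrsim|V(A)-V(B)|^2 .
\]
Let $f$ be linear, and let $u$ minimize $J(v)=\int F(Dv)-f(v)$ in an affine space. Since $J(\frac{u+v}2)\ge J(u)$, every $v$ in this space satisfies
\begin{equation}\label{gap}
\int|V(Dv)-V(Du)|^2\lesssim J(v)-J(u).
\end{equation}
Note that convergence of $V(Dv_n)$ in $L^2$ implies convergence of $Dv_n$ in $L^p$, because $V^{-1}$ is continuous and $|V^{-1}(B)|^p=|B|^2$.

The function $G$ is locally Lipschitz, being a difference of convex functions. By (F2), its Lipschitz constant on $\{|A|\le R\}$ is $o(R^{p-1})$ as $R\to\infty$. In particular,
\begin{equation}\label{growth}
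|A|^p\lesssim F(A)\lesssim1+|A|^p,\qquad|F(A)-F(B)|\lesssim(1+|A|+|B|)^{p-1}|A-B| .
\end{equation}

\begin{lemma}\label{l:G}
Let $R_0$ be such that $G$ is $C^2$ on $\{|A|>R_0\}$. Set $\Sigma_A=\nabla G(A)$ if $|A|>R_0$ and $\Sigma_A=0$ otherwise, and let $G_A(B)=G(B)-G(A)-\Sigma_A:(B-A)$. For every $\eps>0$ there is $C_\eps$ such that, for all $A,B\in\M$,
\[
|G_A(B)|\le\eps|V(A)-V(B)|^2+C_\eps\mathbf 1_{|V(A)|\le C_\eps}.
\]
\end{lemma}

\begin{proof}
Let $R=|A|+|B|$. We claim that $|G_A(B)|\le o(R^{p-2})|A-B|^2$ as $R\to\infty$. If $|A-B|\le R/4$, the segment $[A,B]$ lies in $\{R/4\le|\cdot|\le R\}$, and the claim follows from Taylor's formula and (F2). If $|A-B|>R/4$, it follows from $|G_A(B)|\le o(R^{p-1})|A-B|$. By \eqref{alg}, the first term of the bound suffices for $R\ge R_\eps$. For $R\le R_\eps$, both $G_A(B)$ and $V(A)$ are bounded.
\end{proof}

\subsection{Rigid Motions and Divergence-Free Fields}

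We use the following standard facts, valid for $1<p<\infty$ (see \cite{DRS}). On the torus, $\|\nabla w\|_{L^p}\lesssim\|Dw\|_{L^p}$. On a ball $B$ of radius $s$, for each $w\in W^{1,p}(B)$ there is a rigid motion $R$ such that
\begin{equation}\label{korn}
s^{-1}\|w-R\|_{L^p(B)}+\|\nabla(w-R)\|_{L^p(B)}\lesssim\|Dw\|_{L^p(B)}.
\end{equation}
On a ball or an annulus, the Bogovski\u\i{} operator $\mathcal B$ is a right inverse of the divergence. It is bounded from mean-free $L^p$ functions to $W^{1,p}_0$, and the bound on the gradient is invariant under dilations.

\begin{lemma}\label{l:rigid}
Let $v\in\W$, $x\in\T^d$ and $r\le1/8$. There is $\tilde v\in\W$ such that $\tilde v-v\in W_0^{1,p}(B(x,2r))$, $D\tilde v=0$ in $B(x,r)$, and
\[
\|\nabla(\tilde v-v)\|_{L^p}\lesssim\|Dv\|_{L^p(B(x,2r))}.
\]
\end{lemma}

\begin{proof}
Let $R$ be given by \eqref{korn} in $B(x,2r)$. Let $\chi\in C_c^\infty(B(x,2r))$ be equal to $1$ on $B(x,r)$, with $|\nabla\chi|\lesssim1/r$. The function $\nabla\chi\cdot(v-R)=\D(\chi(v-R))$ has zero mean on the annulus $B(x,2r)\setminus\overline{B(x,r)}$. With the Bogovski\u\i{} operator of this annulus, take
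\[
\tilde v=v-\chi(v-R)+\mathcal B\big(\nabla\chi\cdot(v-R)\big).\qedhere
\]
\end{proof}

\end{document}
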